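# Dynamic Deterministic $(1/\epsilon)^{O(1/\epsilon)}$-Approximate Distance Oracles with $n^{\epsilon}$ Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic distance oracle for weighted undirected graphs under edge insertions and deletions. For any $\epsilon\in[1/\log^{1/10}n,1]$, it has $O(n^\epsilon)$ worst-case update time, approximation $(2/\epsilon)^{O(1/\epsilon)}$, and query time $O(1/\epsilon^3)$. The best previous such oracle, by Haeupler, Long and Saranurak, has approximation $2^{\mathrm{poly}(1/\epsilon)}$ and query time $O(\log\log n/\epsilon^4)$. In the fully dynamic setting, our approximation was previously known only against an oblivious adversary, with amortized update time and polynomial query time.

We also show that, under the combinatorial Boolean matrix multiplication conjecture, every combinatorial oracle with $O(n^\epsilon)$ update and query time has approximation $2^{\Omega(1/\epsilon)}$. For such oracles, our approximation is therefore optimal up to a factor $O(\log(2/\epsilon))$ in the exponent.

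## 1 Introduction

A *fully dynamic distance oracle* stores an $n$-vertex undirected graph $G$ whose edges are inserted and deleted one at a time. It has *approximation* $\alpha$ if it answers each query $(u,v)$ with a value between $\mathrm{dist}_G(u,v)$ and $\alpha\cdot\mathrm{dist}_G(u,v)$. We ask how small $\alpha$ can be when an update may take $n^\epsilon$ time.

For static graphs, an overhead of $n^\epsilon$ buys approximation $O(1/\epsilon)$ [TZ05]. The same holds under deletions alone, with randomization and amortization [Che18]. With both kinds of updates, the known bounds are much weaker.

**Upper Bounds.** Forster, Goranci, Nazari and Skarlatos [FGNS23] obtained approximation $(1/\epsilon)^{O(1/\epsilon)}$. Their oracle assumes an oblivious adversary, has amortized update time, and takes $\tilde O(n^{\epsilon/8})$ time per query. Following Chuzhoy and Zhang [CZ23], Haeupler, Long and Saranurak [HLS24] gave a deterministic oracle with worst-case update time and fast queries. Its approximation is $2^{\mathrm{poly}(1/\epsilon)}$ for an unspecified polynomial; the bound for their routers alone is $2^{O(1/\epsilon^4)}$. Approximation $\mathrm{poly}(1/\epsilon)$ has since been achieved for one batch of $f$ edge failures [HLRS26], but with polynomial preprocessing and $\tilde O(f^5n^\epsilon)$ time for the batch.

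**Open Question 1.1.** *Can a deterministic oracle with worst-case update time and fast queries match the approximation of [FGNS23]?*

**Lower Bounds.** Earlier conditional lower bounds [ABKZ22, ABF23, JX23] give only $\alpha=\Omega(1/\epsilon)$. They were derived from the 3SUM and APSP hypotheses, which have recently been refuted [AV26]. They also leave room for the goal stated in [HLS24]: approximation $2k-1$ with $O(n^{1/k})$ update time.

**Open Question 1.2.** *Must the approximation be exponential in $1/\epsilon$?*

**Our Results.** We answer the first question affirmatively.

**Theorem 1.3.** *Let $G$ be a fully dynamic undirected graph with $n$ vertices, initial size $m_0$, and polynomially bounded positive integer lengths. For every $\epsilon\in[1/\log^{1/10}n,1]$, there is a deterministic distance oracle with approximation $(2/\epsilon)^{O(1/\epsilon)}$, initialization time $O(m_0n^\epsilon)$, worst-case update time $O(n^\epsilon)$, and query time $O(1/\epsilon^3)$.*

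| | Approximation | Query time | Deterministic? | Worst-case? |
|---|---|---|---|---|
| [FGNS23] | $(1/\epsilon)^{O(1/\epsilon)}$ | $\tilde O(n^{\epsilon/8})$ | no | no |
| [CZ23] | $(\log\log n)^{2^{O(1/\epsilon^3)}}$ | $2^{\mathrm{poly}(1/\epsilon)}\log n\log\log n$ | yes | no |
| [KMP24] | $n^{o(1)}$ | $O(\log^2n)$ | yes | yes |
| [HLS24] | $2^{\mathrm{poly}(1/\epsilon)}$ | $O(\log\log n/\epsilon^4)$ | yes | yes |
| **Theorem 1.3** | $(1/\epsilon)^{O(1/\epsilon)}$ | $O(1/\epsilon^3)$ | yes | yes |

*Table 1: Fully dynamic oracles with $O(n^\epsilon)$ update time, for $\epsilon\le 1/2$.*

Our answer to the second question is conditional. The *BMM conjecture* is equivalent to the statement that no combinatorial algorithm detects a triangle in an $N$-vertex graph in $O(N^{3-\delta})$ time for a constant $\delta>0$ [VW18]; see [CLW26] for recent progress. As usual, "combinatorial" is an informal term that excludes fast matrix multiplication. Our oracle is combinatorial.

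**Theorem 1.4.** *Fix an integer $L\ge1$ and constants $\alpha<3^L$ and $\epsilon<1/(2L)$. Suppose a fully dynamic algorithm $\alpha$-approximates the distance between two fixed vertices of an unweighted undirected graph, with polynomial initialization time and $O(n^\epsilon)$ amortized update and query time. Then a combinatorial reduction yields triangle detection in $O(N^{3-\delta})$ time for some $\delta>0$.*

Under the conjecture, combinatorial oracles thus need $\alpha\ge3^{\lceil1/(2\epsilon)\rceil-1}$. In particular, for $k\ge7$ they cannot have approximation $2k-1$ with $O(n^{1/k})$ update and query time.

### 1.1 Our Techniques

**Robust Clustering.** Section 4 finds clusters whose diameter stays small under batches of deletions. Similar objects appear in the router decompositions of [HLS24, CP25]. Our recursion follows Chuzhoy's distanced matching game and hierarchical support structure [Chu23], which build on [CGL+20]. Pruning with a separate threshold for each batch comes from the routers of [HLS24]. The additional guarantee we prove is that the diameter bound depends on the number of vertices in the cluster's own subproblem, whatever their degrees.

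**Vertex Sparsifiers with Ranks.** Section 5 shrinks a graph by a factor $n^{\Theta(\epsilon)}$. It uses pivots as in [TZ05, ASZ20, KMP24]. As with the densities of [HLS24], an edge to a cluster center is backed by many paths. The new ingredient is a system of *ranks*, which bounds the total loss from cluster diameters over all layers.

**Repairs in the Newest Layer.** Section 6 sends all repairs directly to the newest layer. A repair can then have size $n^{\Theta(\epsilon)}$ without this factor compounding. The passage from batches to worst-case updates is the standard one of [NSW17, JS21].

**Nested Gadgets.** Section 7 starts from the vector–matrix–vector gadget used in dynamic lower bounds [AV14, HKNS15]. We nest this gadget so that all depths test the same triangle instance, and their gaps multiply.

### 1.2 Future Work

A factor $\log(1/\epsilon)$ remains between the exponents of our two theorems. It is also open whether Theorem 1.4 has an analogue for algorithms that use fast matrix multiplication. Finally, we treat only distance queries, whereas the oracle of [HLS24] can also report paths.

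**Organization.** Sections 2 and 3 contain an overview and preliminaries. Sections 4–6 prove Theorem 1.3. Section 7 proves Theorem 1.4 and can be read separately.

## 2 Overview

Let $k=\Theta(1/\epsilon)$, $B=n^{\Theta(\epsilon)}$ and $K=\mathrm{poly}(k)$. We group the updates into $k$ batches whose size bounds fall by a factor $B$ each time. After batch $j$ we build a graph $H_j$, called a *layer*, of size roughly $n^2/B^j$. We can afford to lose $K^{O(1)}$ in approximation per layer.

**Paying for Clusters.** To shrink a layer, we replace its dense parts by stars around new centers. A star must remain valid under later deletions. For a cluster found among $B^t$ vertices, we can certify diameter about $K^t$. Since $t$ can be as large as $k$, paying this at every layer would give $K^{\Theta(k^2)}$.

Instead, the center receives a rank, and the lengths of edges at a vertex of rank $r$ may be too small by a factor $K^r$. Clustering $B^t$ vertices of rank $r$ creates a center of rank about $r+t$. The sum of $B^{\mathrm{rank}}$ over all vertices is thus nearly conserved. Ranks therefore stay below $k+O(1)$, and a single final multiplication by $K^{k+O(1)}$ corrects all lengths.

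**Handling Deletions.** A deletion in a layer has two effects. It destroys a few edges of later layers, and it forces us to restore up to $B^{O(1)}$ edges that the sparsifier had discarded. The first effect compounds across layers, so we keep it below $\gamma=B^{O(1/k^2)}$. The restored edges go straight into the newest layer. The layers in between see only their endpoints, and each endpoint produces at most $\gamma$ further endpoints per layer.

## 3 Preliminaries

**Notation.** The size of a graph is $|H|=|V(H)|+|E(H)|$. The input graph is simple. Auxiliary graphs may have parallel edges and edges of length zero. We use the word RAM with $O(\log n)$-bit words.

**Global Parameters.** For an absolute constant $c_0\ge144$, fixed in Section 6.3, let
$$k=\lceil c_0/\epsilon\rceil,\qquad B=\lceil n^{2/k}\rceil,\qquad q=k^8,\qquad K=40q^2,$$
$$\sigma=\lceil B^{2k/q}\rceil,\qquad \lambda=\sigma^{k^4},\qquad \gamma=\lambda^{12k}.$$
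Exponents written as $B^{O(1)}$ are independent of $k$ and $c_0$.

We may assume that $n$ exceeds a large constant. Since $\log\sigma=\Omega(\log^{1/5}n)$ and $k=O(\log^{1/10}n)$, the number $\sigma$ exceeds $16^{2k}$ and any fixed polynomial in $k\log n$. We use this without comment. Also $\lambda\le B^{3/k^3}$, so
$$\sigma^q=\lambda^{k^4}\ge B^{2k},\qquad \gamma^{4k}\le B.\tag{1}$$

Dictionaries are tries of degree $\Theta(B)$ on $O(\log n)$-bit keys. A lookup takes $O(k)$ time and an insertion takes $O(kB)$ time.

**Ball Carving.** We use the following form of ball growing [Awe85].

**Lemma 3.1.** *Let $\mathcal Q$ be a family of at most $B^{2k}$ walks in a graph, each of length at most $h$. In near-linear time we can find vertex-disjoint rooted trees of radius at most $qh$, and keep at least $|\mathcal Q|/\sigma$ walks, each with all its vertices in one tree.*

*Proof.* Take a vertex on a remaining walk. Let $c_i$ count the remaining walks that meet its ball of radius $ih$ in the remaining graph. As $c_0\ge1$ and $c_q\le\sigma^q$, there is a first $i<q$ with $c_{i+1}\le\sigma c_i$. Output a shortest-path tree of the ball of radius $(i+1)h$. Keep the $c_i$ walks meeting the smaller ball; they lie inside the larger one. Remove the larger ball and the $c_{i+1}$ walks meeting it, and repeat. The work is charged to what is removed. ∎

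## 4 Robust Clustering

All graphs in this section are unweighted. Its main result is the following.

**Theorem 4.1.** *Let $J$ be a bipartite multigraph with left side $U$ and at most $B^{2k}$ edges. In $B^{O(1)}|J|$ time we can find vertex-disjoint subgraphs, called clusters, each with an integer grade $t\ge0$, such that:*

1. *The clusters contain at least $|E(J)|/\lambda^5$ edges.*
2. *The sum of $B^t$ over the clusters is at most $|U|$.*
3. *Given $F\subseteq E(J)$, we can compute in $B^{O(1)}|F|$ time an edge set $\mathrm{prune}(F)\supseteq F$ of size at most $\lambda^{11k}|F|$. For any $F_1,\dots,F_k$, if two edges of a cluster of grade $t$ lie in no $\mathrm{prune}(F_j)$, then their left endpoints are within distance $K^{t+1}$ in $J-\bigcup_jF_j$.*

Note that $\mathrm{prune}(F_j)$ does not depend on the other batches.

### 4.1 Finding a Core or a Cut

A set $Y\subseteq V(W)$ is *$(d,\mu)$-robust* if it comes with a rule that, given $F\subseteq E(W)$, prunes at most $\mu|F|$ of its vertices, with the following guarantee. For any $F_1,\dots,F_k$, the vertices of $Y$ pruned for no $F_j$ are pairwise within distance $d$ in $W-\bigcup_jF_j$.

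**Lemma 4.2.** *Let $W$ be a multigraph and $D\ge1$ an integer. Let $T$ be a set of $N=b^t$ vertices, where $16\le b\le B$ and $0\le t\le2k$. In $\lambda^{O(t)}B^{O(1)}(|W|+ND)$ time we can find one of the following.*

- *A **core**: a $(K^t,\lambda^{5t}/D)$-robust set $Y\subseteq T$ of size $\lfloor b/4\rfloor^t$, whose rule runs in $\lambda^{O(t)}B^{O(1)}|F|$ time.*
- *A **cut**: a set $C$ of at most $ND/\lambda^3$ edges, and sets $X,X'\subseteq T$ of size $\lceil N/(8\sigma)\rceil$ each, with $\mathrm{dist}_{W-C}(X,X')>4q$.*

*Proof.* We may assume that $b$ divides $D$. Otherwise, replace each edge by $b$ copies and $D$ by $bD$. A core carries over by deleting all copies of an edge together. A cut carries over by taking the edges whose copies are all cut. This is done only once, since recursive calls keep $b$ and $D$.

We use induction on $t$. For $t=0$, return $Y=T$. For $t\ge1$, put $g=N/b$, $b'=\lfloor b/4\rfloor$ and $h=8q^2$.

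**Routing.** We will route paths in $W$. Let $C$ be the set of edges used by $\lambda^4$ of the paths routed so far, including discarded ones.

The procedure $\mathrm{Route}(X,X',\delta)$ takes disjoint sets of equal size $a$. It greedily routes $X$–$X'$ paths with at most $h$ edges in $W-C$, using each vertex as an endpoint at most $\delta$ times, until no such path remains. Routing a maximal family of shortest paths increases the distance between the vertices that still have quota. So at most $h$ blocking-flow phases suffice, and the time is $O(h(|W|+a\delta))$.

The call *succeeds* if it routes at least $a\delta/2$ paths. Otherwise, more than half of each set still has quota. This gives at least $a/2$ disjoint *far pairs*, meaning pairs at distance greater than $h$ in $W-C$. They stay far because $C$ only grows.

**The Algorithm.** We maintain a list of disjoint *subcores* and a collection of disjoint far pairs. A vertex of $T$ is *free* if it is in neither. We stop when there are $b'$ subcores, or when at least $N/4$ vertices are in far pairs. Until then at least $N/2\ge g$ vertices are free, and we make the following *attempt*.

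1. Choose a set $T'$ of $g$ free vertices, and let $W'$ be the empty graph on $T'$. Recurse on $(W',T')$. If the result is a cut $(C',X,X')$, delete $C'$ from $W'$ and run $\mathrm{Route}(X,X',D)$. For each routed path, add an edge between its ends to $W'$. Recurse again, and continue until a core $Y'$ is returned.
2. For each listed subcore $Y''$, run $\mathrm{Route}(Y',Y'',D/b)$. The paths form the *link* between $Y'$ and $Y''$. Then add $Y'$ to the list.

If a call to Route fails, record its far pairs and abandon the attempt. If this happens in step 2, also remove $Y''$ from the list.

**Step 1 Has Fewer Than $\sigma^3$ Successful Calls.** Suppose it has $\sigma^3$. Put $a=\lceil g/(8\sigma)\rceil$, and let $C^*$ be the union of the cuts preceding these calls. Then $|C^*|\le\sigma^3gD/\lambda^3\le aD/4$.

Let $W_j$ be the graph on $T'$ formed by the edges outside $C^*$ that were added by the first $j$ calls. Write $x_i(v)$ for the number of vertices within distance $i$ of $v$. Consider the potential
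$$\Psi(W_j)=\sum_{v\in T'}\sum_{i=1}^{2q}\ln x_i(v)\le2qg\ln g.$$

Let $vv'$ be an edge of $W_j$ added by call $j$. Its ends are more than $4q$ apart in $W_{j-1}$. In that graph,
$$\prod_{i=0}^{2q-1}\frac{x_{i+1}(v)\,x_{i+1}(v')}{x_i(v)\,x_i(v')}\le g^2\le\sigma^{2q}.$$
So for some $i$, both $x_{i+1}(v)\le\sigma x_i(v)$ and $x_{i+1}(v')\le\sigma x_i(v')$. Say $x_i(v')\ge x_i(v)$. The new edge adds the radius-$i$ ball of $v'$ to the disjoint radius-$(i+1)$ ball of $v$. The term of $v$ in $\Psi$ thus grows by at least $\ln(1+1/\sigma)\ge1/(2\sigma)$.

Call $j$ contributes at least $aD/4$ edges to $W_j$, and at most $D$ at each vertex. So at least $a/4$ terms grow, and $\Psi$ grows by at least $g/(64\sigma^2)$. This gives $\sigma^3\le128q\sigma^2\ln g$, a contradiction.

**The Size of $C$.** A subcore has $y=(b')^{t-1}\ge g/\sigma$ vertices. Hence every failure puts at least $g/(8\sigma)$ vertices into far pairs, and there are at most $2\sigma b+1$ failures. Each failure removes at most one subcore, so there are at most $b'+2(2\sigma b+1)\le5\sigma b$ attempts. An attempt routes at most $(\sigma^3+1)gD$ paths. Therefore
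$$|C|\le h\cdot5\sigma(\sigma^3+1)ND/\lambda^4\le ND/\lambda^3.$$

**The First Case: Many Far Pairs.** Suppose there are $p\ge N/8$ far pairs, with vertex set $S$. Let $\Gamma_i(Z)$ be the set of vertices of $S$ within distance $4qi$ of $Z$ in $W-C$. Starting from $Z=S$ and $i=0$, we maintain $|Z|\le\sigma^{q-i}$ and $|\Gamma_i(Z)|>3p/2$.

Split $Z$ into $\sigma$ parts of size at most $\sigma^{q-i-1}$. Some part $Z'$ has $|\Gamma_i(Z')|>3p/(2\sigma)$. If $|\Gamma_{i+1}(Z')|>3p/2$, continue with $Z'$ and $i+1$. Otherwise, $\Gamma_i(Z')$ and $S\setminus\Gamma_{i+1}(Z')$ are more than $4q$ apart, and each has at least $N/(8\sigma)$ vertices. We return $C$ together with subsets of these two sets.

We never reach $i=q$. At that point a single ball of radius $4q^2=h/2$ would contain more than $p$ vertices of $S$, and hence a far pair.

**The Second Case: $b'$ Subcores.** Every two subcores are linked. We return their union $Y$, with the following rule for a set $F$.

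- Call a routed path *broken* if it meets $F$. Apply the rule of each subcore to the edges of its graph $W'$ whose paths are broken, and prune the resulting vertices.
- Call a link path *spoiled* if it is broken or one of its ends has just been pruned. Call a link *bad* if at least a $1/k$ fraction of its paths are spoiled.
- Prune every subcore that has at least $b'/(4k)$ bad links.

Put $\mu=\lambda^{5(t-1)}$. At most $\lambda^4|F|$ paths are broken, so the first step prunes at most $\mu\lambda^4|F|/D$ vertices. Each vertex is an end of at most $D$ link paths, so at most $s=2\mu\lambda^4|F|$ paths are spoiled. A link has at least $yD/(2b)$ paths. Thus the last step prunes at most
$$y\cdot\frac{8k}{b'}\cdot\frac{2kbs}{yD}\le\frac{128k^2s}{D}$$
vertices. The total is at most $\lambda^{5t}|F|/D$.

Now take $F_1,\dots,F_k$. Within a subcore, two vertices that are never pruned by the first step remain within distance $hK^{t-1}$ in $W-\bigcup_jF_j$.

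Consider two never-pruned vertices in different subcores. Each of these subcores has fewer than $b'/4$ links that are ever bad. As $b'\ge4$, some third subcore has a never-bad link to both. Each of these two links contains a path that is never spoiled. Joining the two paths inside the three subcores gives distance at most $3hK^{t-1}+2h\le K^t$.

**The Running Time.** There are $\sigma^{O(1)}B^2$ calls to Route and $O(q\sigma)$ further searches. There are at most $5\sigma^4b$ recursive calls, each on a graph of size at most $(\sigma^3+1)ND/b$. So the total instance size grows by $\sigma^{O(1)}$ per recursion level, which gives the time bound. The pruning rule handles only broken paths, spoiled paths and pruned vertices, which it finds through stored incidence lists. There are $\lambda^{O(t)}|F|$ of these over all recursion levels. ∎

### 4.2 Proof of Theorem 4.1

**The Algorithm.** Run the following procedure, starting with $W=J$.

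1. Group the left vertices by degree into ranges $[D,2D)$, where $D$ is a power of two. Keep only the group with the most edges. If it has $N$ vertices, then now $ND\le|E(W)|<2ND$.
2. If $N\le\lambda^2$, output the edges at one left vertex as a cluster of grade $0$, and return.
3. Set $C=\emptyset$. Apply Lemma 3.1 to $W-C$, with its edges as the walks and $h=1$.
   - If every tree has at most $N/\lambda$ left vertices, recurse on the kept edges of each tree, and return.
   - Otherwise, some tree has $N'>N/\lambda$ left vertices. Put $t=\lceil\log_BN'\rceil$ and $b=\lfloor(N')^{1/t}\rfloor$. Apply Lemma 4.2 to $W-C$, $D$, and $b^t$ of these vertices. If it returns a cut, add the cut edges to $C$ and carve again. If it returns a core $Y$, output all edges of $W$ at $Y$ as a cluster of grade $t-1$, and return.

The call to Lemma 4.2 is valid, since $t\le2k$ and $\min\{\lambda,\sqrt B\}<(N')^{1/t}\le B$. Moreover,
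$$b^t\ge\lfloor b/4\rfloor^t\ge N'/16^t\ge N/(\lambda\sigma).$$

**The Number of Cuts.** Vertices of one tree are within distance $2q$ in $W-C$. So each cut moves at least $(N/(8\lambda\sigma^2))^2$ pairs of left vertices from distance at most $2q$ to distance greater than $4q$. A call thus finds at most $64\lambda^2\sigma^4$ cuts, and $|C|\le64\sigma^4ND/\lambda\le|E(W)|/2$ throughout.

**Correctness.** By (1), the recursion depth is at most $k^4$. A call that recurses passes on at least a $1/\sigma^2$ fraction of its edges. So at least a $\lambda^{-2}$ fraction of $E(J)$ reaches the leaf calls. Each leaf call outputs at least a $\lambda^{-3}$ fraction of its edges. This proves item 1.

The leaf calls are vertex-disjoint, and one that outputs grade $t$ has at least $B^t$ left vertices. This proves item 2.

For item 3, apply the rule of each core to the part of $F$ in its graph $W-C$. Let $\mathrm{prune}(F)$ consist of $F$ and all cluster edges at pruned vertices. These vertices have degree below $2D$, so the size is at most $(1+2\lambda^{10k})|F|$. The distance bound follows from robustness, and is trivial for the clusters of step 2.

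The time bounds follow from Lemma 4.2 and $\lambda^{O(k)}\le B^{O(1)}$. ∎

## 5 Vertex Sparsifiers with Ranks

**Definition 5.1.** A *ranked graph* has nonnegative integer edge lengths $\ell$ and nonnegative integer vertex ranks $r$. The *weight* of a vertex $v$ is $B^{r(v)}$ if $r(v)>0$, and zero otherwise. At level $i$, a *hub* is a vertex of rank greater than $i$, and the *cost* of an edge is
$$c_i(uv)=K^{\max\{i,r(u),r(v)\}}\,\ell(uv).$$
A *placement* maps vertices into a metric space, in which infinite distances are allowed. An edge $e$ is *$i$-sound* if its ends are placed within distance $c_i(e)$.

**Theorem 5.2.** *Let $0\le i<k$. Let $H$ be a ranked graph with $|H|\le B^{k+22}$, lengths $n^{O(1)}$, and ranks at most $2k$. Suppose that at level $i$ it has $\nu$ hubs, of total weight $\Phi$, and that all other vertices have degree at most $3$.*

*In $B^{O(1)}|H|$ time we can build a ranked graph $\hat H$ on $V(H)$ and new vertices, and a subgraph $R\subseteq\hat H$, with the following properties. We call the vertices of $V(R)\cap V(H)$ pivots.*

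1. ***Size.*** *$|R|\le\gamma\min\{|H|,\ |H|/B^2+B^9\nu\}$. The new vertices have total weight at most $\gamma(\Phi+B^{i-10}|H|)$.*
2. ***Lists.*** *For $v\in V(H)$, we store the sequence $\mathrm{List}(v)$ of vertices settled by Dijkstra's algorithm from $v$ in $H$, ending at the first pivot if there is one. Each list has at most $B^2$ vertices. Each non-pivot is on at most $B^4$ lists.*
3. ***Attachments.*** *Each $v\in V(H)$ has at most $\gamma$ attachments. An attachment is a path in $\hat H$ with at most $B^9$ edges, from $v$ to a new vertex called its portal. Its inner vertices are new and have rank $0$. The attachments of pivots lie in $R$.*
4. ***Damage.*** *Given $F\subseteq E(H)$, we can compute in $B^{O(1)}|F|$ time sets $\mathrm{kill}(F)\subseteq E(\hat H)$ and $\mathrm{evict}(F)\subseteq E(H)$. They satisfy $|\mathrm{kill}(F)|\le\gamma|F|$, $F\subseteq\mathrm{evict}(F)$, and $|\mathrm{evict}(F)|\le\gamma B^9|F|$.*

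*Moreover, fix any $F_1,\dots,F_k\subseteq E(H)$, and call an edge of $\hat H$ alive if it is in no $\mathrm{kill}(F_j)$.*

5. ***Completeness.*** *Let $P$ be a path in $H$ from $u$ to $v\ne u$ that avoids every $\mathrm{evict}(F_j)$. Then there is a $u$–$v$ walk of alive edges with length at most $30K^5\ell(P)$. It consists of an attachment of $u$, a possibly empty walk in $R$, and a reversed attachment of $v$. The attachment may be omitted at an end that is a pivot.*
6. ***Soundness.*** *Any placement of $V(H)$ under which all edges of $H-\bigcup_jF_j$ are $i$-sound extends to one under which all alive edges of $\hat H$ are $i$-sound.*

Throughout this section, $\Delta=B^9$.

### 5.1 The Construction

**Initial Pivots.** From each vertex, run Dijkstra's algorithm until it settles a hub, settles $B^2$ vertices, or exhausts the component. Let $A_0$ consist of the hubs, a greedy hitting set for the lists with $B^2$ vertices, and all vertices on more than $B^4$ lists. Then $|A_0|\le\nu+\sigma|H|/B^2$.

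Let $p(v)$ be the first vertex of $A_0$ on the list of $v$, and truncate the list there. It is a nearest vertex of $A_0$, and it exists unless the component of $v$ avoids $A_0$. For $v\notin A_0$, let $N(v)$ be this list without $p(v)$. For $v\in A_0$, let $N(v)=\{v\}$.

**Demands.** A *step* from $u$ to $x$ is the Dijkstra path from $u$ to some $y\in N(u)$, followed by an edge $yx$. This last edge is the *key* of the step. A *demand* is a step, optionally preceded by the path from $p(u)$ to $u$, and optionally followed by the path from $x$ to $p(x)$. It has the same key as its step.

There are $O(B^2|H|)$ demands. Each has at most $3B^2$ edges and contains hubs only at its ends.

An edge lies on Dijkstra paths from at most $2B^4$ sources, all outside $A_0$. Each such source starts at most $3B^2$ steps and ends at most $3B^4$ steps. An edge is also the key of at most $2B^4$ steps. Hence every edge lies in $O(B^8)\le\Delta$ demands.

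A demand has *class* $(h,r)$ if $h$ is the least number in $\{0,1,2,4,\dots\}$ that bounds its length, and $r$ is the maximum of $i$ and the ranks of its ends. There are $O(k\log n)$ classes. Call an end of larger rank the *head*, breaking ties arbitrarily, and the other end the *tail*.

**Serving the Demands.** For each class $(h,r)$, repeat the following *round* while more than $2\sigma\Delta\nu$ of its demands are unserved.

Apply Lemma 3.1 to these demands, in the subgraph induced by the vertices of rank at most $r$. A tree is *small* if it holds fewer than $\Delta$ kept demands, and *large* otherwise. If at least half of the kept demands are in small trees, declare those demands served and end the round.

Otherwise, form a bipartite multigraph $J$ whose edges are the kept demands in large trees. Its vertices are sets of demands, called *blocks*, and each demand joins the two blocks that contain it.

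- In each large tree, sort the demands by the preorder numbers of their tails. Cut this sequence into blocks of $\Delta$ demands, the last possibly shorter. These are the right vertices.
- If $r=i$, form the left vertices in the same way from the heads. If $r>i$, every head is a hub of rank $r$, and all demands with the same head form one left vertex.

The *span* of a right block is the smallest subtree containing its tails. For a left block we use the heads. The *anchor* of a block is the top vertex of its span. The descendants of a vertex are consecutive in preorder, so each tree edge lies in at most two spans on each side. A block whose span contains an edge has at most $\Delta$ demands.

The condition for running the round gives $|E(J)|\ge\Delta\nu$. So each side of $J$ has at most $2|E(J)|/\Delta$ vertices.

Apply Theorem 4.1 to $J$. For each cluster of grade $t$, create a new *center* of rank $\max\{0,r+t-3\}$. A block is a *member* of a cluster if it meets at least $\theta=\Delta/(8\lambda^5)$ of its edges. Declare a cluster edge served if both its blocks are members.

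At most $\theta|V(J)|\le|E(J)|/(2\lambda^5)$ cluster edges are left unserved. Hence every round serves at least a $1/(4\sigma\lambda^5)$ fraction of the unserved demands of its class. There are therefore at most $\lambda^6$ rounds over all classes, and at most $\sigma^2\Delta\nu$ demands are never served.

The pivot set $A$ consists of $A_0$ and the endpoints of the keys of the never-served demands. Truncating the lists at $A$ gives item 2.

**The Graphs $\hat H$ and $R$.** Put a separate copy of every tree of every round into $\hat H$. A copy of a hub keeps its rank, and all other copies have rank $0$. In each copied tree, mark:

- the root, the pivots and the anchors;
- the vertices whose depth, counted in edges, is in the least populated residue class modulo $\Delta$;
- all lowest common ancestors of the vertices above.

Then add four kinds of edges.

- A *connector* of length zero joins each vertex of $H$ to each of its copies.
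- A *shortcut* joins each marked non-root vertex to its nearest marked proper ancestor. It has the length of the tree path between them. These tree paths are edge-disjoint.
- A *spoke* of length $K^5h$ joins a center of class $(h,r)$ to the copied anchor of each of its members.
- The key of each never-served demand is copied, with the same endpoints.

The graph $R$ consists of $A$, the connectors at $A$, the shortcuts, the spokes and the copied keys. An attachment of $v$ follows a connector and then climbs to the first marked vertex, which is its portal. There is at most one attachment per round, and the depth marks bound its number of edges by $\Delta$. All copies of pivots, and so of hubs, are marked. This gives item 3.

Each round takes $B^{O(1)}|H|$ time, and $\lambda^6\le B$.

### 5.2 Proof of Theorem 5.2

It remains to prove items 1, 4, 5 and 6.

**Size.** A round has $O(|H|/B^7)$ blocks, so it adds $O(|A|+|H|/B^7)$ to $|R|$. Both $|A|$ and the number of copied keys are at most $\min\{|H|,\ \sigma|H|/B^2+3\sigma^2\Delta\nu\}$. This gives the bound on $|R|$.

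The copies of hubs in one round have weight at most $\Phi$. By Theorem 4.1(2), the centers of a round have weight at most $B^{r-3}|U|$, where $U$ is the left side of $J$. This is at most $\Phi$ if $r>i$, and $O(B^{i-10}|H|)$ if $r=i$. Summing over the rounds proves item 1.

**Damage.** Given $F$, kill all copies of its edges and all shortcuts whose tree paths meet $F$. Declare a demand *lost* if it was served by a small tree that meets $F$.

For a round with a graph $J$, let $F_J$ consist of the edges of $J$ that meet $F$ as walks, or that belong to a block whose span meets $F$. Then $|F_J|\le5\Delta|F|$. Declare the demands in $\mathrm{prune}(F_J)$ lost. If at least a $1/k$ fraction of the cluster edges at a member lie in $\mathrm{prune}(F_J)$, kill its spoke and declare all its cluster edges lost.

Let $\mathrm{evict}(F)$ consist of $F$ and the keys of all lost demands.

In one round, at most $s=5\lambda^{11k}\Delta|F|$ demands are pruned. So at most $2ks/\theta=80k\lambda^{11k+5}|F|$ spokes are killed, and at most $(2k+1)s$ demands are lost. A round also kills at most $2|F|$ tree edges and shortcuts. Summing over at most $\lambda^6$ rounds gives the size bounds in item 4. All these sets can be listed from stored incidence lists within the stated time.

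**Completeness.** First consider a served demand of class $(h,r)$ that is lost for no $F_j$.

If it was served by a small tree, that tree is intact, and we join its ends through the root. Otherwise, both its spans are intact and both its spokes are alive. We then climb from each end to its anchor and cross the two spokes.

Each climb is an attachment followed by shortcuts. So the ends of the demand are joined by an alive walk of the form required in item 5. Its length is at most $2qh+2K^5h$, which is at most $6K^5$ times the length of the demand.

Now consider $P$. Any key of a never-served demand on $P$ has an alive copy in $R$, and its ends are pivots. Splitting $P$ at these edges, we may assume that it has none. Then every demand whose key is on $P$ is served and never lost.

Let $x_0=u$. Given $x_a\ne v$, let $x_{a+1}$ be the first later vertex of $P$ outside $N(x_a)$, or $v$ if there is none. Let $\ell_a$ be the length of $P$ between these two vertices. There is a step from $x_a$ to $x_{a+1}$ that has its key on $P$ and length at most $\ell_a$.

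If $x_{a+1}\ne v$, then $x_{a+1}\notin N(x_a)$, so $\mathrm{dist}_H(x_a,A_0)\le\ell_a$. Hence $\mathrm{dist}_H(x_{a+1},p(x_{a+1}))\le2\ell_a$. Extending the steps to these pivots gives demands that join $u,p(x_1),p(x_2),\dots,v$ in order. Their total length is at most $5\ell(P)$. Concatenate their walks. The attachments at the intermediate pivots lie in $R$, so item 5 follows.

**Soundness.** Place each copy of a vertex with its original. Connectors and alive copies of edges are then $i$-sound. The tree path of a shortcut has no inner hub, so the shortcut costs at least as much as that path. Hence alive shortcuts are $i$-sound.

Consider a cluster of grade $t$ in class $(h,r)$. If it has an edge that is never pruned, place its center with the anchor of the left block of that edge. Otherwise, place the center arbitrarily.

An edge of $J$ that is in none of the sets $(F_j)_J$ gives an intact walk between the anchors of its blocks. This walk has length at most $(2q+1)h$ and uses only vertices of rank at most $r$. So the two anchors are placed within distance $K^r(2q+1)h$.

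A member with an alive spoke has less than a $1/k$ fraction of its cluster edges pruned for each $F_j$. One of these edges is therefore never pruned. By Theorem 4.1(3), the anchor of the member is placed within distance
$$(K^{t+1}+1)\,K^r(2q+1)h\le K^{r+t-3}\cdot K^5h$$
of the center. The right side is at most the cost of the spoke. This proves item 6. ∎

## 6 Fully Dynamic Distance Oracles

We first prove a version of Theorem 1.3 for batches that arrive online.

**Theorem 6.1.** *Suppose $G$ receives batches $\pi^{(1)},\dots,\pi^{(k)}$ of edge deletions and insertions, where $|\pi^{(j)}|\le2B^{k-j+1}$. We can initialize in $B^{O(1)}|G|$ time and process batch $j$ in $B^{k-j+O(1)}$ time, without modifying any data written earlier. After batch $k$, we can answer $K^{7k+12}$-approximate queries in $O(k^3)$ time. If all batches are empty, the total construction time is $B^{O(1)}|G|$.*

### 6.1 The Layers

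We build ranked graphs $H_0,\dots,H_k$, which may share vertices. The vertices of $G$ have rank $0$.

To *finish* a layer $H_j$, replace each non-hub of degree $d>3$ by a path of $d$ vertices with edges of length zero. Give one incident edge to each vertex of the path. One of them keeps the old name and rank, and the others are new and have rank $0$. This multiplies the size by at most $5$. If $j<k$, then apply Theorem 5.2 at level $j$ to obtain $\hat H_j$ and $R_j$. If $j=k$, compute all distances in $H_k$.

The layer $H_0$ is the initial graph, finished. Later layers contain inserted edges and copies of edges from earlier graphs $H_i$ and $\hat H_i$.

For $i<j$, let $F_i^{(j)}$ be the set of edges of $H_i$ that *die* in batch $j$. These are the edges of $G$ that were placed in $H_i$ and are deleted by $\pi^{(j)}$, together with the copies in $H_i$ of edges in
$$F_{i'}^{(j)}\cup\mathrm{kill}\big(F_{i'}^{(j)}\big),\qquad i'<i.$$
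An edge is *alive* until it dies or is killed. These sets are stored with batch $j$.

**Processing Batch $j$.**

1. Put the inserted edges into $H_j$, and let $Z$ be the set of their endpoints.
2. For $i=0,\dots,j-1$:
   - (a) Compute $F_i^{(j)}$, $\mathrm{kill}(F_i^{(j)})$ and $\mathrm{evict}(F_i^{(j)})$.
   - (b) Add the endpoints of all evicted edges to $Z$. Copy the alive evicted edges into $H_j$.
   - (c) Declare the vertices of $Z\cap V(H_i)$ to be *terminals* of $H_i$. Copy into $H_j$ the alive edges in the union of their attachments, giving new names to the inner vertices. Add the portals of these attachments to $Z$.
3. Copy the alive edges of $R_{j-1}$ into $H_j$, and finish $H_j$.

The inner vertices of attachments do not enter $Z$. This is why the factor $B^9$ does not compound.

**Lemma 6.2.** *For all $j$, we have $|H_j|\le M_j:=B^{k-j+22}$. All ranks are at most $k+12$, and all lengths are $n^{O(1)}$.*

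*Proof.* We use induction on $j$. The claim holds for $H_0$ because $n^2\le B^k$.

Let $\Phi_j$ be the total weight of the vertices created in $\hat H_0,\dots,\hat H_{j-1}$. We have $\Phi_0=0$. For $i<j$, Theorem 5.2(1) gives $\Phi_{i+1}\le\Phi_i+\gamma(\Phi_i+B^{k+12})$. By (1),
$$\Phi_j\le(1+\gamma)^kB^{k+12}\le B^{k+12.5}.$$
This bounds the ranks. It also shows that $H_i$ has at most $B^{k-i+11.5}$ hubs, so
$$|R_{j-1}|\le2\gamma M_{j-1}/B^{1.5}\le M_j/10.$$

Write $f=|\pi^{(j)}|$. An edge that can die or be killed is copied at most once into each later layer. Hence
$$|F_i^{(j)}|\le f+(1+\gamma)\sum_{i'<i}|F_{i'}^{(j)}|,$$
and so $|F_i^{(j)}|\le(2+\gamma)^if$.

Iteration $i$ of step 2 adds at most $2\gamma B^9|F_i^{(j)}|$ vertices to $Z$, and then multiplies $|Z|$ by at most $1+\gamma$. Thus $|Z|\le\gamma^{4k}B^9f\le B^{10}f$ throughout. Steps 1 and 2 therefore create at most $B^{20}f\le2M_j/B$ edges. After finishing,
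$$|H_j|\le5(M_j/10+6M_j/B)\le M_j.$$

Finally, the largest length grows by a factor of at most $6K^5B^2\le B^3$ per layer, and $B^{3k}=n^{O(1)}$. ∎

So Theorem 5.2 applies to every layer, and batch $j$ takes $B^{k-j+O(1)}$ time. If all batches are empty, then $|H_{j+1}|\le5\gamma|H_j|$, and (1) bounds the total time by $B^{O(1)}|G|$.

### 6.2 The Query Algorithm

Fix the state after batch $k$. Let $d_i$ denote distance in the union of the alive edges of $H_i,\dots,H_k$, with $d_i(v,v)=0$ for every $v$. For $i<k$, a vertex is an *exit* of layer $i$ if it is a pivot of $H_i$, is a terminal of $H_i$, or is not in $H_i$.

**Lemma 6.3.** *For $u,v\in V(G)$, we have $d_0(u,v)\le\mathrm{dist}_G(u,v)\le K^{k+12}d_0(u,v)$.*

*Proof.* Every current edge of $G$ is alive in the layer where it was placed. This gives the first inequality.

For the second, place the vertices of $G$ at themselves, in the current metric of $G$. We show by induction on $j$ that the placement extends so that all alive edges of $H_j$ are $j$-sound. Place renamed and split vertices with their originals. Every alive edge of $H_j$ is a current edge of $G$, an edge of length zero from finishing, or a copy of an alive edge of some $H_i$ or $\hat H_i$ with $i<j$. The first two kinds are sound. The third kind is $i$-sound by induction and Theorem 5.2(6), and hence $j$-sound.

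By Lemma 6.2, every cost is at most $K^{k+12}$ times the length. The triangle inequality finishes the proof. ∎

**Lemma 6.4.** *Let $i<k$. Every vertex of a layer after $H_i$ is an exit of layer $i$. If $u,v$ are exits of layer $i$, then $d_{i+1}(u,v)\le30K^5d_i(u,v)$.*

*Proof.* Let $w\in V(H_i)$, and let $H_j$ be the first later layer that contains it. The vertex $w$ existed before $\hat H_i$ was built, so it is not a new vertex of any $\hat H_{i'}$ with $i'\ge i$. There are three ways for it to enter $H_j$.

- It enters in step 1, or in an iteration $i'\le i$ of step 2. Then it is in $Z$ when the terminals of $H_i$ are declared.
- It enters in an iteration $i'>i$. Then $w\in V(H_{i'})$, contradicting the choice of $j$.
- It enters in step 3. Then it is a pivot of $H_{j-1}$, and the choice of $j$ gives $j-1=i$.

So $w$ is an exit.

Now take a path realizing $d_i(u,v)$. Keep its edges from later layers. Replace each evicted edge of $H_i$ by its copy, which is alive because the edge itself is alive. The remaining maximal subpaths lie in $H_i$, avoid evicted edges, and end at pivots or terminals. Apply Theorem 5.2(5) to each of them. The resulting walks use alive edges of $R_i$ and alive attachments of terminals. All of these have alive copies in later layers. ∎

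**The Algorithm.** We compute estimates $Q_i(u,v)$ recursively. The value $Q_k=d_k$ is read from the table of $H_k$.

Let $i<k$. If $u$ is an exit of layer $i$, put $u^+=u$ and $\delta_u=0$. Otherwise, let $u^+$ be the first exit on $\mathrm{List}(u)$ in $H_i$, if there is one, and put $\delta_u=\mathrm{dist}_{H_i}(u,u^+)$. Then $u^+$ is a nearest exit, and it exists whenever the component of $u$ in $H_i$ has an exit.

Let $Q_i(u,v)$ be the least of the following values that is defined, or $\infty$ if neither is:

- (i) $\mathrm{dist}_{H_i}(u,v)$, if $u$ is not an exit and $v$ appears on $\mathrm{List}(u)$ before every exit;
- (ii) $\delta_u+Q_{i+1}(u^+,v^+)+\delta_v$.

The oracle returns $K^{k+12}Q_0(u,v)$.

**Correctness.** We prove $d_i\le Q_i\le K^{6(k-i)}d_i$ by downward induction on $i$.

Both ends of a dead edge of $H_i$ are terminals. Every edge on the Dijkstra paths used in (i) and (ii) has an end that is not an exit. These paths are therefore alive, which gives $Q_i\ge d_i$.

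For the upper bound, take a path $P$ of length $d=d_i(u,v)<\infty$. By Lemma 6.4, a non-exit has no edges in later layers.

If $P$ contains an exit, then the first exit from either end is reached inside $H_i$. So $\delta_u,\delta_v\le d$. If $P$ contains no exit, then it lies in $H_i$. In that case either (i) gives a value of at most $d$, or $\delta_u\le d$ and hence $\delta_v\le2d$.

Unless (i) already suffices, we thus have $\delta_u+\delta_v\le3d$ and $d_i(u^+,v^+)\le4d$. Lemma 6.4 gives
$$Q_i(u,v)\le3d+K^{6(k-i-1)}\cdot120K^5d\le K^{6(k-i)}d.$$
Together with Lemma 6.3, this gives approximation $K^{7k+12}$. The answer is $\infty$ exactly when $u$ and $v$ are disconnected.

**The Query Time.** Each layer stores the positions and distances on its lists in a dictionary. For each $i<j$, batch $j$ also stores a dictionary that maps $u$ to the first vertex on its list in $H_i$ that this batch made a terminal. Only non-pivot terminals need to be recorded. Each is on at most $B^4$ lists, so building these dictionaries fits in the time for the batch.

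Finding $u^+$ takes $O(k)$ lookups. A query thus makes $O(k^2)$ lookups and takes $O(k^3)$ time. This proves Theorem 6.1. ∎

### 6.3 Proof of Theorem 1.3

Measure time by the number of updates, and let $p_j=B^{k-j}$. A *level-$j$ version* consists of the data written for batch $j$ in Theorem 6.1 and a pointer to a level-$(j-1)$ version. A level-$0$ version is an initialization. At time $0$ we build one version of each level, using empty batches.

At every later time $\tau$ divisible by $p_j$, we start a level-$j$ version for the graph at time $\tau$.

- For $j=0$, we reconstruct this graph from the previous level-$0$ version and the update log.
- For $j\ge1$, we build on the newest completed level-$(j-1)$ version. The batch is the net change since the time that version represents.

For $j<k$, the work is spread evenly over the next $p_j$ updates. For $j=k$, it is done immediately. Queries use the newest level-$k$ version and its ancestors.

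At time $\tau$, the newest completed level-$(j-1)$ version represents a time of at least $\tau-2p_{j-1}$. So each batch meets the size bound of Theorem 6.1. Completed versions are never modified, so several later versions can share one. We name new vertices by their level and a serial number within their version. These names have $O(\log n)$ bits and are unique along every chain of versions.

A level-$j$ version costs $p_jB^{O(1)}$ time. Each update therefore costs $O(B^{c})$ time in the worst case, and initialization costs $O(m_0B^c)$, for an absolute constant $c$. Since $B\le n^{4/k}$, choosing $c_0\ge4c$ gives $B^c\le n^\epsilon$. The approximation is $K^{7k+12}=(2/\epsilon)^{O(1/\epsilon)}$, and the query time is $O(1/\epsilon^3)$. ∎

## 7 The Lower Bound: Proof of Theorem 1.4

The notation in this section is independent of the earlier sections. Fix an integer $w$ with $\alpha(w+4L)<3^Lw$, and a large constant $d$ with $3d\ge2L+1$.

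By taking three copies of the vertex set and padding, we may assume that the triangle instance is tripartite, with each part identified with $[b]^d$ for $b=\lceil N^{1/d}\rceil$. Encode a triple of vertices, one from each part, as a string $z\in[b]^{3d}$. The digit $z_p$ belongs to the vertex in part $p\bmod3$.

Let $E_p(z)$ say that the two vertices outside part $p\bmod 3$ are adjacent. We use two facts:

- $E_p(z)$ does not depend on $z_p$.
- For every $p$, the string $z$ is a triangle if and only if $E_p(z)$, $E_{p+1}(z)$ and $E_{p+2}(z)$ all hold.

**The Construction.** A *clock* $x$ runs through $[b]^{3d-2}$ in lexicographic order. For $0\le l\le L$ and each $y\in[b]^{2(L-l)}$, we have a gadget of height $l$ with terminals $s_y$ and $t_y$. A gadget of height $0$ is a path with $w$ edges.

Let $l\ge1$, and put $p=3d-2(L-l)-2$. The gadget $y$ contains row vertices $u_{y,a}$, column vertices $v_{y,a'}$, and the subgadgets $(a,a',y)$ of height $l-1$, for all $a,a'\in[b]$. With $z=(x_1,\dots,x_p,a,a',y)$, its edges are as follows.

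| Edge | Present when |
|---|---|
| $s_y$ to $u_{y,a}$ | $E_{p+2}(z)$ |
| $u_{y,a}$ to $s_{(a,a',y)}$ | $E_p(z)$ |
| $t_{(a,a',y)}$ to $v_{y,a'}$ | always |
| $v_{y,a'}$ to $t_y$ | $E_{p+1}(z)$ |

The first condition does not depend on $a'$, and the last does not depend on $a$, so these edges are well defined.

The dynamic graph is the unique gadget of height $L$. It has $n=O(b^{2L})$ vertices. At each clock value we update its edges and query the distance between its terminals.

**Correctness.** Suppose $z$ is a triangle, and consider the clock value $(z_1,\dots,z_{3d-2})$. In each gadget of positive height indexed by a suffix of $z$, all four edges for $z$ are present. They lead through the subgadget indexed by the next longer suffix. So the queried distance is at most $w+4L$.

Suppose there is no triangle. We claim that, at every clock value, the terminals of a gadget of height $l$ are at distance at least $3^lw$ inside it. This is clear for $l=0$.

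For $l\ge1$, a simple path between the terminals starts at a row and ends at a column. It moves between rows and columns only by crossing a subgadget from one terminal to the other. So it crosses an odd number of subgadgets. If it crossed exactly one, the three conditions for that subgadget would give a triangle. It therefore crosses at least three, which proves the claim.

By the choice of $w$, the $\alpha$-approximate answers distinguish the two cases.

**The Running Time.** There are $b^{3d-p-2}$ gadgets of height $l$. Their edges of the first and last kinds number at most $2b^{3d-p-1}$. These change only when $x_1,\dots,x_p$ changes, which happens at most $b^p$ times. Their edges of the second kind number at most $b^{3d-p}$. These do not depend on $x_p$, so they change at most $b^{p-1}$ times.

Each height thus causes $O(b^{3d-1})$ adjacency lookups and updates, and there are $b^{3d-2}$ queries. Initialization takes $b^{O(L)}$ time, which is $O(b^{3d-1})$ for large enough $d$. The total time is
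$$O\big(b^{3d-1+2L\epsilon}\big)=O\big(N^{3-(1-2L\epsilon)/d}\big).$$
Since $\epsilon<1/(2L)$, the theorem follows. ∎
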